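\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}

\title[Harmonic maps into cones and Einstein manifolds]
{Harmonic maps into cones and a sharp extension theorem for conformally compact Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^{n+1}$ be a conformally compact Einstein manifold, and let $f$ map its conformal boundary into a unit sphere of any dimension, or into any closed CAT(1) manifold. We prove that $f$ extends over $M$ whenever $(n-1)|df|^2$ is at most the scalar curvature for some metric in the conformal infinity. The constant is sharp, and the only exception occurs on hyperbolic space. This carries the theorem of Witten and Yau to all degrees. The proof is a Bochner argument for harmonic maps into the cone over the target.
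\end{abstract}

\maketitle

\section*{Introduction}

Let $(M^{n+1},g)$ be a connected conformally compact Einstein manifold with $\Ric=-ng$ and conformal boundary $\Sigma$. Witten and Yau \cite{WY} discovered that if $\Sigma$ has positive Yamabe invariant, then $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(M)$ is onto. Other proofs and extensions are due to Cai and Galloway \cite{CG}, X.~Wang \cite{Wang}, and P.~Li and J.~Wang \cite{LiW}. Leung and Wan \cite{LW} brought harmonic maps to the subject. They showed that $[(\bar M,\Sigma),(N,*)]$ is trivial for every compact nonpositively curved manifold $N$.

These conclusions concern the pair $(\bar M,\Sigma)$ in degrees zero and one, and positivity alone gives nothing similar in degree two. The black hole metrics on $\R^2\times\Sp^{n-1}$ \cite{HP,Wit} have conformal infinity $\Sp^1\times\Sp^{n-1}$, and the circle bounds a disc in the interior. However, these metrics exist only when the circle is short compared with the scale set by the scalar curvature. One is therefore led to ask which part of the topology of $\Sigma$ must survive in $M$. In the language of maps, what replaces the theorem of Leung and Wan when the target may have positive curvature, and so can detect topology in every degree? We give a sharp answer.

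Our Einstein manifolds are connected and conformally compact of order $C^2$, with smooth conformal infinity. By a \emph{CAT(1) manifold} we mean a closed Riemannian manifold, possibly disconnected, with sectional curvature at most $1$ and injectivity radius at least $\pi$. The unit spheres $\Sp^m$, $m\ge0$, are examples, and every closed Riemannian manifold becomes one after scaling. We write $R_h$ for the scalar curvature of a metric $h$, and $|df|_h^2=\tr_h f^*g_N$.

\begin{mthm}\label{thm-ext}
Let $(M^{n+1},g)$, $n\ge2$, be a conformally compact Einstein manifold, and let $f:\Sigma\to N$ be a smooth map into a CAT(1) manifold. Suppose that some metric $h$ in the conformal infinity satisfies
\begin{equation}\label{eq-hyp}
R_h\ge(n-1)|df|_h^2 .
\end{equation}
Then either $f$ extends to a continuous map $\bar M\to N$, or $M$ is hyperbolic space and $f$ is a homothety of $(\Sigma,h)$ onto a totally geodesic unit $n$-sphere in $N$.
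\end{mthm}

Nothing is assumed about the topology, sectional curvature or symmetry of $M$. For $N=\Sp^0$, the theorem is the connectedness theorem of Witten--Yau and Cai--Galloway. The identity map of the round sphere gives equality in \eqref{eq-hyp} and extends over no filling. So the constant $n-1$ cannot be lowered, and the theorem also contains the rigidity of hyperbolic space among fillings of the round sphere \cite{Qing,DJ,LQS}.

The same method gives bounds on the fundamental group that depend only on the dimension.

\begin{mthm}\label{thm-pi}
Let $(M^{n+1},g)$, $n\ge2$, be a conformally compact Einstein manifold, and let $h$ be a metric in its conformal infinity with $R_h\ge n(n-1)$. Put $\kappa=\sqrt{1+2/n}$.
\begin{enumerate}
\item[(a)] Every loop of length $\ell$ in $M$ is freely homotopic in $\bar M$ to a loop in $\Sigma$ of $h$-length at most $\kappa(\ell+\pi)$.
\item[(b)] The kernel of $\pi_1(\Sigma)\to\pi_1(M)$ is normally generated by free loops of $h$-length at most $3\pi\kappa$. In particular, $\pi_1(\Sigma)\cong\pi_1(M)$ if every noncontractible loop in $\Sigma$ is longer than $3\pi\kappa$.
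\item[(c)] The filling radius of $(\Sigma,h)$ with $\Z_2$ coefficients is at most $\pi\kappa/2$.
\end{enumerate}
\end{mthm}

As an application, we show that the only Einstein filling of $\Sp^1(\lambda)\times\Sp^{n-1}$ is the hyperbolic one whenever the radius $\lambda$ is at least $1/\sqrt{n-2}$. Chang, Yang and Zhang \cite{CYZ} proved this for sufficiently large $\lambda$. For $n=3$ our range is $\lambda\ge1$, while black hole fillings exist for $\lambda\le1/\sqrt3$. We also give explicit homogeneous metrics of positive sectional curvature on spheres that force cohomology in every Einstein filling.

The Einstein equation enters only through the inequality $\Ric\ge-ng$ and the expansion at infinity. By \cite{CDLS}, each smooth metric $h$ in the conformal infinity determines a collar $(0,t_0]\times\Sigma$ on which
\begin{equation}\label{eq-collar}
\begin{gathered}
g=t^{-2}(dt^2+h_t),\qquad h_t=h+t^2h^{(2)}+O(t^3),\\
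\tr_h h^{(2)}=-J,\qquad J=\frac{R_h}{2(n-1)},
\end{gathered}
\end{equation}
with $h_t$ of class $C^3$ on $[0,t_0]\times\Sigma$. Put $L=\Delta-(n+1)$. Let $u$ be Lee's positive solution of $Lu=0$ with $u\sim1/t$ \cite{Lee}. We solve the same equation for a map $F$ into the cone over $N$, with $F\sim f/t$. The cone is contractible and nonpositively curved, so this is always possible. If $F$ misses the vertex, then $F/|F|$ extends $f$. Our main analytic result is therefore a nonvanishing theorem.

\begin{mthm}\label{thm-main}
Let $(M^{n+1},g)$, $n\ge2$, be a connected conformally compact manifold satisfying $\Ric\ge-ng$ and \eqref{eq-collar}. Let $f:\Sigma\to N$ be a smooth map into a CAT(1) manifold satisfying \eqref{eq-hyp}, and let $F$ be the map given by lemma \ref{lem-exist}. Then either
\[
|F|>|\nabla u|\quad\text{everywhere on }M,
\]
or $M$ is hyperbolic space and $f$ is a homothety onto a totally geodesic unit $n$-sphere in $N$.
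\end{mthm}

The starting point is Lee's observation that $u^2-|\nabla u|^2$ is superharmonic, which Qing \cite{Qing} later used for rigidity. We prove the same property for $F$, across the vertex, and then apply the maximum principle twice. The second application produces the sharp constant. Passing from a CAT(1) target to its cone is a known device in the regularity theory of harmonic maps; see for instance \cite{BFH}.

Condition \eqref{eq-hyp} is of the kind that appears in the theorems of Llarull \cite{Ll} and Listing \cite{Lis}; see \cite{WWXZ} for the nonspin case. Those theorems restrict maps of nonzero degree on a closed manifold, and correspond to the case $N=\Sp^n$ here. For targets of lower dimension, the obstruction to extending $f$ depends on the interior of $M$, and theorem \ref{thm-ext} restricts that interior.

In section \ref{sec-asym} we construct $F$ and find its expansion at infinity. Section \ref{sec-non} contains the Bochner inequality and the proof of theorem \ref{thm-main}. Theorems \ref{thm-ext} and \ref{thm-pi} and their applications are proved in section \ref{sec-app}.

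\section{Asymptotic behavior of harmonic maps into cones}\label{sec-asym}

In this section and the next, $(M^{n+1},g)$ is connected and conformally compact, $n\ge2$, $\Ric\ge-ng$, and \eqref{eq-collar} holds. For $\tau\le t_0$ we set
\[
E_\tau=\{0<t<\tau\},\qquad \Sigma_\tau=\{t=\tau\},\qquad M_\tau=M\setminus E_\tau .
\]
Functions on $\Sigma$ are regarded as functions on the collar that are independent of $t$. The symbols $\nabla$ and $\Delta$ refer to $g$. We write $w=O_1(t^j)$ if $|w|+|\nabla w|=O(t^j)$. On balls of a fixed radius in the collar, $g$ is uniformly controlled in rescaled coordinates, so interior elliptic estimates hold with uniform constants.

By \eqref{eq-collar},
\[
\Delta=t^2\partial_t^2-(n-1)t\partial_t-\bigl(Jt^2+O(t^3)\bigr)t\partial_t+t^2\Delta_{h_t}.
\]
Hence, for a smooth function $v$ on $\Sigma$,
\begin{equation}\label{eq-L}
\begin{gathered}
L(v/t)=t(\Delta_hv+Jv)+O(t^2),\\
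L(tv)=-2ntv+O(t^3),\qquad L(t^2)=-3(n-1)t^2+O(t^4).
\end{gathered}
\end{equation}

We begin with the linear theory, which is due to Lee \cite{Lee} for $M$ itself. We need it on coverings too, so we include the proof.

\begin{lem}\label{lem-lin}
Let $M'$ be a connected Riemannian covering of $M$, with boundary $\Sigma'$ and the lifted collar.
\begin{enumerate}
\item[(a)] Let $U\subset M'$ be open and $c\ge n+1$. Suppose that $w$ is locally Lipschitz on $\bar U$ and bounded above, that $\Delta w\ge cw$ weakly in $U$, and that $w\le0$ on $\partial U$. Then $w\le0$.
\item[(b)] If $w$ is smooth and bounded on some $E_\tau$ and $Lw=O(t^j)$, where $j=1$ or $2$, then $w=O_1(t^j)$.
\item[(c)] Let $v:\Sigma'\to\R^q$ be bounded together with all its derivatives. There is a unique solution $V=\cP v$ of $LV=0$ that is bounded outside the collar and satisfies
\[
V=\frac vt+\frac t{2n}(\Delta_hv+Jv)+O_1(t^2).
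\]
The function $u=\cP1$ is positive, and $|\cP v|\le u$ if $|v|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix $o\in M'$. The function $\phi=\cosh d(o,\cdot)$ is proper, and $\Delta\phi\le(n+1)\phi$ weakly by the Laplacian comparison theorem. For $\epsilon>0$, the function $w-\epsilon\phi$ is a subsolution of $\Delta-c$ whose positive part has compact support in $U$. So $w\le\epsilon\phi$, and we let $\epsilon\to0$.

(b) By \eqref{eq-L}, $Lt^j\le-t^j$ on $E_\tau$ after decreasing $\tau$. Apply (a) to $\pm w-At^j$ with $A$ large. The gradient bound follows from interior estimates.

(c) Let $V_0$ be the sum of the two displayed terms, multiplied by a cutoff function of $t$. By \eqref{eq-L}, $LV_0$ is bounded and is $O(t^2)$. Solving Dirichlet problems on an exhaustion, with constants as barriers, gives a bounded solution of $Lw=-LV_0$. Put $V=V_0+w$ and use (b). Uniqueness follows from (a). The function $u$ is lifted from $M$, where it tends to $+\infty$ at infinity, so it is positive by the strong maximum principle. If $|v|\le1$, apply (a) to $|V|-u$.
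\end{proof}

For a map $F$ into a Euclidean space, we put
\[
W(F)=|F|^2-|\nabla F|^2 .
\]
In general the boundary value of $W(\cP v)$ involves second derivatives of $v$. They disappear when $v$ has unit length.

\begin{lem}\label{lem-bv}
Let $f$ and $\nu$ be $\R^q$-valued functions on $\Sigma'$, bounded together with their derivatives, with $|f|=1$ and $\langle f,\nu\rangle=0$. If
\begin{equation}\label{eq-exp}
F=\frac ft+\frac t{2n}(\Delta_hf+Jf-\nu)+O_1(t^2),
\end{equation}
then
\[
W(F)=\frac2nJ-\frac{n+2}n|df|_h^2+O(t).
\]
In particular, $W(u)=\frac2nJ+O(t)$.
\end{lem}

\begin{proof}
Write $F=f/t+tf_1+O_1(t^2)$. Then
\begin{align*}
|F|^2&=t^{-2}+2\langle f,f_1\rangle+O(t),\\
|\nabla F|^2&=t^{-2}-2\langle f,f_1\rangle+|df|_h^2+O(t).
\end{align*}
Since $\langle f,\Delta_hf\rangle=-|df|_h^2$, we have $2n\langle f,f_1\rangle=J-|df|_h^2$.
\end{proof}

Now let $N$ be a CAT(1) manifold. Embed it isometrically in a unit sphere $\Sp^{q-1}\subset\R^q$. This can be done by applying Nash's theorem in a small ball of a flat torus in the sphere. Let $A$ be the second fundamental form of $N$ in $\Sp^{q-1}$, and let
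\[
\cC=\{\sigma z:\sigma\ge0,\ z\in N\}\subset\R^q .
\]
For $z\in N$ define a function on $\cC$ by $c_z(\sigma z')=\sigma\cos\min\{d_N(z,z'),\pi\}$. The length metric of $\cC$ is given by
\begin{equation}\label{eq-cone}
d(\xi,\sigma z)^2=|\xi|^2+\sigma^2-2\sigma c_z(\xi).
\end{equation}
Our assumptions make $N$ a CAT(1) space, so $\cC$ is CAT(0) by Berestovskii's theorem \cite[II.1A, II.3.14, II.4.16]{BH}. The inclusion $\cC\subset\R^q$ is bi-Lipschitz and preserves the lengths of curves. Thus the Sobolev maps into $\cC$ of Korevaar and Schoen are the $\cC$-valued maps in $W^{1,2}(\,\cdot\,,\R^q)$, with the usual energy density.

We use the following facts about energy minimizing maps $\Phi$ from Riemannian domains into a complete CAT(0) space.
\begin{enumerate}
\item[(H1)] The Dirichlet problem is solvable. A minimizer is locally Lipschitz, with a bound depending only on its energy and the local geometry of the domain. For two minimizers, $d^2(\Phi_0,\Phi_1)$ is weakly subharmonic \cite[\S\S2.2, 2.4]{KS}.
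\item[(H2)] For each point $\xi$ of the target, $\Delta d^2(\Phi,\xi)\ge2|\nabla\Phi|^2$ weakly \cite{GS}, \cite[\S3]{Fr}. Consequently $d(\Phi,\xi)$ is weakly subharmonic.
\item[(H3)] If the domain has Ricci curvature at least $-n$, then $\Delta|\nabla\Phi|^2\ge-2n|\nabla\Phi|^2$ as distributions \cite[Theorem 1]{Fr}.
\end{enumerate}

To apply these facts to the operator $L$, we add a variable. Let $\psi(s)=\cos(\sqrt{n+1}\,s)$ on the interval $I=\{\sqrt{n+1}\,|s|<1\}$. For an open set $U\subset M$, we call $F:U\to\cC$ \emph{$L$-harmonic} if the map
\[
\tilde F(p,s)=\psi(s)F(p)
\]
minimizes energy under compactly supported changes on $U\times I$. If $N=\Sp^{q-1}$, this just means $LF=0$. A reader interested only in spheres may take $F=\cP f$ and skip the rest of this section.

\begin{lem}\label{lem-prop}
An $L$-harmonic map $F$ is locally Lipschitz and satisfies, weakly,
\begin{gather}
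\Delta|F|^2=2|\nabla F|^2+2(n+1)|F|^2,\label{eq-norm}\\
L|F|\ge0,\qquad L\,c_z(F)\le0\quad(z\in N).\label{eq-sub}
\end{gather}
Where $F\ne0$, it is smooth, and with $\bar f=F/|F|$ we have
\begin{equation}\label{eq-EL}
LF=|F|\tr_gA(d\bar f,d\bar f).
\end{equation}
A locally uniformly bounded sequence of $L$-harmonic maps has a subsequence that converges locally uniformly to an $L$-harmonic map.
\end{lem}

\begin{proof}
The variations $(1+\epsilon\eta)\tilde F$, with $\eta$ of compact support, give $\Delta|\tilde F|^2=2|\nabla\tilde F|^2$ on $U\times I$. Since $\psi''=-(n+1)\psi$, this is \eqref{eq-norm}.

By \eqref{eq-cone}, $-c_z$ is the locally uniform limit of $d(\cdot,\sigma z)-\sigma$ as $\sigma\to\infty$. So (H2) shows that $\psi|F|$ and $-\psi c_z(F)$ are subharmonic on $U\times I$. This is \eqref{eq-sub}.

Away from the vertex, $\tilde F$ is a continuous weakly harmonic map into a smooth manifold, so it is smooth. Its Laplacian in $\R^q$ is $\psi LF$, and the harmonic map equation is \eqref{eq-EL}.

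Finally, \eqref{eq-norm} turns local bounds for $|F_i|$ into local energy bounds. By (H1), a subsequence converges locally uniformly to a locally Lipschitz map $F$. On a smooth relatively compact domain in $U\times I$, let $\Phi$ be the minimizer with the boundary values of $\tilde F$. The subharmonic functions $d^2(\Phi,\tilde F_i)$ tend to zero uniformly on the boundary. Hence $\Phi=\tilde F$.
\end{proof}

\begin{lem}\label{lem-exist}
For every smooth map $f:\Sigma\to N$ there is an $L$-harmonic map $F:M\to\cC$ that is smooth near infinity and satisfies \eqref{eq-exp} with $\nu=\tr_hA(df,df)$.
\end{lem}

\begin{proof}
Let $F_\tau$ minimize
\[
\mathcal E(G)=\int_{M_\tau}|\nabla G|^2+(n+1)|G|^2
\]
among the $\cC$-valued $W^{1,2}$ maps equal to $uf$ on $\Sigma_\tau$. This class is weakly closed, and it is nonempty because $uf$ can be multiplied by a cutoff function. So a minimizer exists.

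Any competitor for $\tilde F_\tau$ can be written as $\psi(s)G(p,s)$, and
\[
|\partial_s(\psi G)|^2=\psi^2|\partial_sG|^2+(n+1)\psi^2|G|^2+\partial_s\bigl(\psi\psi'|G|^2\bigr).
\]
Up to a fixed boundary term, its energy is therefore
\[
\int_I\psi^2\Bigl(\mathcal E(G(\cdot,s))+\int_{M_\tau}|\partial_sG|^2\Bigr)ds .
\]
This is least for $G=F_\tau$. Thus $F_\tau$ is $L$-harmonic in the interior of $M_\tau$.

We next construct barriers. By \eqref{eq-sub} and the weak maximum principle, $|F_\tau|\le u$. Since $N$ is compact and embedded, there is a constant $\Lambda$ with
\[
c_z(z')\ge1-\Lambda+\Lambda\langle z,z'\rangle\qquad(z,z'\in N).
\]
Let $V=\cP f$, so that $V=uf+O(t)$. The function
\[
c_z(F_\tau)-(1-\Lambda)u-\Lambda\langle z,V\rangle
\]
is a supersolution of $L$. It is at least $-C\tau$ on $\Sigma_\tau$, and hence on all of $M_\tau$. By lemma \ref{lem-prop}, along a sequence $\tau\to0$ we obtain an $L$-harmonic limit $F:M\to\cC$ with
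\[
|F|\le u,\qquad c_z(F)\ge(1-\Lambda)u+\Lambda\langle z,V\rangle\quad(z\in N).
\]
At a point $(t,y)$ of the collar, take $z=f(y)$. Then $c_z(F)\ge u-Ct$, and \eqref{eq-cone} gives
\[
|F-uf|^2\le d(F,uf)^2\le2u\bigl(u-c_z(F)\bigr)\le C .
\]
So near infinity $F$ is nonzero and smooth, $\sigma=|F|$ equals $1/t+O(1)$, and $\bar f=f+O(t)$.

It remains to improve this estimate. Where $F\ne0$, the smooth Bochner formula \eqref{eq-boch} below shows that $|\nabla F|^2$ is subharmonic. By \eqref{eq-norm}, its integral over a unit ball in the collar is $O(t^{-2})$. The mean value inequality gives $|\nabla F|=O(1/t)$. Thus $\nabla\log\sigma$ and $\nabla\bar f$ are bounded. Equation \eqref{eq-EL} implies
\[
\Delta\bar f=-2\langle\nabla\log\sigma,\nabla\bar f\rangle-|\nabla\bar f|^2\bar f+\tr_gA(d\bar f,d\bar f),
\]
so $|\Delta\bar f|\le C|\nabla\bar f|$. The oscillation of $\bar f$ on unit balls is $O(t)$, and interior estimates give $|\nabla\bar f|=O(t)$.

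Now $F-V$ is bounded, and $L(F-V)=O(t)$ by \eqref{eq-EL}. Lemma \ref{lem-lin}(b) gives $F=f/t+O_1(t)$, and hence $\bar f=f+O_1(t^2)$. Substituting this into \eqref{eq-EL}, we get $LF=t\nu+O(t^2)$. By \eqref{eq-L},
\[
L\Bigl(F-V+\frac{t\nu}{2n}\Bigr)=O(t^2).
\]
A second application of lemma \ref{lem-lin}(b) proves \eqref{eq-exp}.
\end{proof}

\section{Nonvanishing theorem for harmonic maps}\label{sec-non}

We first extend Lee's inequality to maps into the cone. The weak formula (H3) lacks the Hessian term that the sharp constant requires. It is needed only on the zero set of $F$, where that term makes no difference.

\begin{lem}\label{lem-boch}
Let $F$ be an $L$-harmonic map into $\cC$, or an $\R^q$-valued solution of $LF=0$. Then $\Delta W(F)\le0$ as a distribution. Where $F\ne0$,
\begin{equation}\label{eq-W}
\Delta W(F)\le-2|\nabla dF-F\otimes g|^2 .
\end{equation}
Here $\nabla dF$ is the Hessian of $F$ as a map into $\cC\setminus\{0\}$, respectively $\R^q$.
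\end{lem}

\begin{proof}
Put $e=|\nabla F|^2$. The manifold $\cC\setminus\{0\}$ has nonpositive sectional curvature. Its position vector field is tangent to it and has the identity as its covariant derivative. Where $F\ne0$, the tension field of $F$ is $(n+1)F$ by \eqref{eq-EL}. The Bochner formula therefore gives
\begin{equation}\label{eq-boch}
\begin{split}
\tfrac12\Delta e&\ge|\nabla dF|^2+(n+1)e-ne\\
&=|\nabla dF-F\otimes g|^2+(n+1)|F|^2+e .
\end{split}
\end{equation}
Together with \eqref{eq-norm}, this proves \eqref{eq-W}. For $\R^q$-valued solutions, the computation is valid everywhere.

In the case of the cone, we must still consider $Z=F^{-1}(0)$. The energy density of $\tilde F$ is $\psi^2e+(\psi')^2|F|^2$. Test (H3) against $\eta(p)\chi(s)$, where $\chi\ge0$ is fixed and $\int\chi\psi^2=1$. Using \eqref{eq-norm}, we obtain $\Delta e\ge-C(e+|F|^2)$, and hence
\[
\Delta W(F)\le C(e+|F|^2)
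\]
as distributions. In particular, $\Delta W(F)$ is a signed Radon measure. The gradient of a Lipschitz map vanishes almost everywhere on its zero set, so the right side is zero almost everywhere on $Z$. Thus the measure $\Delta W(F)$ is nonpositive on $Z$. It is nonpositive off $Z$ by \eqref{eq-W}.
\end{proof}

\medskip
\noindent\textbf{Proof of theorem \ref{thm-main}.}
Consider the two functions
\[
S=W(F)+(n+1)W(u),\qquad Q=|F|^2-|\nabla u|^2 .
\]
By lemma \ref{lem-boch}, $S$ agrees almost everywhere with a superharmonic function. Near infinity it is smooth, and lemmas \ref{lem-bv} and \ref{lem-exist} give
\[
S=\frac{n+2}n\Bigl(\frac{R_h}{n-1}-|df|_h^2\Bigr)+O(t).
\]
Hence \eqref{eq-hyp} and the minimum principle imply that $S\ge0$ almost everywhere.

Next put $B=\nabla^2u-ug$, which is trace free. Equation \eqref{eq-norm} and the Bochner formula for $u$ can be written as
\begin{align*}
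\Delta|F|^2&=2(n+2)|F|^2-2W(F),\\
\Delta|\nabla u|^2&\ge2(n+2)|\nabla u|^2+2(n+1)W(u)+2|B|^2 .
\end{align*}
Subtracting, we find
\begin{equation}\label{eq-Q}
\Delta Q-2(n+2)Q\le-2S-2|B|^2\le0 .
\end{equation}
The function $Q$ is locally Lipschitz. It is bounded, because both $|F|^2$ and $|\nabla u|^2$ equal $t^{-2}+O(1)$. Lemma \ref{lem-lin}(a), applied to $-Q$, gives $Q\ge0$. By the strong maximum principle for weak supersolutions, either $Q>0$ everywhere or $Q\equiv0$.

Suppose that $Q\equiv0$. Then \eqref{eq-Q} gives $S=0$ and $\nabla^2u=ug$. The function $u$ attains a positive minimum $c$ at some point $p$. By Tashiro's theorem \cite{Ta}, a complete manifold carrying such a function is hyperbolic space. In polar coordinates about $p$,
\[
g=d\rho^2+\sinh^2\!\rho\,g_{\Sp^n},\qquad u=c\cosh\rho,\qquad \sigma:=|F|=c\sinh\rho .
\]
Now $W(F)=-(n+1)c^2$ is constant, so \eqref{eq-W} gives $\nabla dF=F\otimes g$ away from $p$. For $F=\sigma\bar f$, the radial and tangential parts of this equation are
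\[
\sigma\bar f^*g_N=\nabla^2\sigma-\sigma g,\qquad
\sigma\nabla d\bar f+d\sigma\otimes d\bar f+d\bar f\otimes d\sigma=0 .
\]
The first says that $\bar f^*g_N=g_{\Sp^n}$. Thus $\bar f$ is independent of $\rho$ and defines an isometric immersion $\iota:\Sp^n\to N$. The second, restricted to the spheres about $p$, says that $\iota$ is totally geodesic. Geodesics of length at most $\pi$ in $N$ are minimizing, so $\iota$ is an embedding.

Finally, restrict the identity $\sigma^2\bar f^*g_N=c^2(g-d\rho^2)$ to $\Sigma_t$, multiply by $t^2$, and let $t\to0$. By \eqref{eq-exp} the limit is $f^*g_N=c^2h$. So $f$ is a homothetic covering of $\iota(\Sp^n)$. Hyperbolic space has one end, so $\Sigma$ is connected. Since $n\ge2$, the covering is a diffeomorphism. \qed

\medskip
For maps into the circle, a stronger hypothesis also controls how far the extension moves from its boundary values. Define a $1$-Lipschitz function $r$ on $M$ by
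\[
r=-\log t\ \text{ on }E_{t_0},\qquad r=-\log t_0-d(\cdot,\Sigma_{t_0})\ \text{ on }M_{t_0}.
\]
A \emph{normal ray} from $p$ is a unit speed geodesic $\gamma:[0,\infty)\to M$ with $\gamma(0)=p$ and $r(\gamma(s))=r(p)+s$. Every point has one: follow a shortest path to the collar, and continue along a line $\{y=\text{const}\}$. The endpoint $y\in\Sigma$ of a normal ray is called a \emph{foot} of $p$. These notions lift to coverings. The next proof is in the spirit of the excess estimate of Abresch and Gromoll \cite{AG}.

\begin{lem}\label{lem-phase}
Suppose that $R_h\ge n(n-1)$. Let $M'$ be a connected covering of $M$, and let $v:\Sigma'\to\Sp^1\subset\mathbb C$ have bounded derivatives of all orders and satisfy $|dv|_h^2\le n/(n+2)$. Then $V=\cP v$ has no zeros. The map $V/|V|$ is $1$-Lipschitz, and it sends every normal ray to a path of length at most $\pi/2$.
\end{lem}

\begin{proof}
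Lemmas \ref{lem-bv} and \ref{lem-boch}, applied on $M$, give Lee's estimate $|\nabla u|\le u$. Therefore $\Delta u^{-1}\le-(n-1)u^{-1}$. By the same lemmas, $W(V)$ is bounded and superharmonic on $M'$, and $W(V)\ge-Ct$ on the collar.

Suppose that $\inf W(V)<0$. Then $w=W(V)+\epsilon u^{-1}$ has negative infimum for small $\epsilon>0$. A minimizing sequence stays over a compact subset of $M$, where $\Delta w$ is bounded above by a negative constant. This contradicts the Omori--Yau maximum principle. Hence $|\nabla V|\le|V|$. Since $V\not\equiv0$, Gronwall's inequality shows that $V$ has no zeros. Writing $V=e^{a+i\theta}$ locally, we have
\begin{equation}\label{eq-polar}
|\nabla a|^2+|\nabla\theta|^2\le1 .
\end{equation}
This gives the Lipschitz bound.

Let $\gamma$ be a normal ray from $p$. Since $e^r\le2e^{r(p)}\cosh d(p,\cdot)$ and $u-e^r$ is bounded, lemma \ref{lem-lin} and the Laplacian comparison theorem give
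\[
|V|\le u\le2e^{r(p)}\cosh d(p,\cdot).
\]
Thus $b(s)=a(\gamma(s))-r(p)-\log(2\cosh s)$ is nonpositive. By the expansion of $V$, it is $O(e^{-2s})$. Along $\gamma$, the Cauchy--Schwarz inequality and \eqref{eq-polar} give $|\theta'|+a'\sinh s\le\cosh s$. Since $a'=b'+\tanh s$, this reads
\[
|\theta'|\le\frac1{\cosh s}-b'\sinh s .
\]
Integrating by parts, we conclude that
\[
\int_0^\infty|\theta'|\,ds\le\frac\pi2+\int_0^\infty b\cosh s\,ds\le\frac\pi2 .\qedhere
\]
\end{proof}

\section{Application to conformally compact Einstein manifolds}\label{sec-app}

From now on, $M^{n+1}$ is a conformally compact Einstein manifold.

\medskip
\noindent\textbf{Proof of theorem \ref{thm-ext}.}
Use the collar \eqref{eq-collar} determined by $h$, and apply theorem \ref{thm-main}. Outside the exceptional case, $F$ has no zeros. So $F/|F|$ is a smooth map $M\to N$. By \eqref{eq-exp}, it extends continuously to $\bar M$ with boundary value $f$. \qed

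\medskip
The theorem has a conformally invariant consequence. It bounds the Yamabe invariant $Y(\Sigma)$ of the conformal infinity by the topology of the filling.

\begin{cor}
Let $n\ge3$. If a smooth map $f$ from $\Sigma$ to a CAT(1) manifold does not extend over $\bar M$, then
\[
Y(\Sigma)\le(n-1)\Bigl(\int_\Sigma|df|_h^n\,dv_h\Bigr)^{2/n}.
\]
Equality implies that $M$ is hyperbolic space.
\end{cor}

\begin{proof}
Suppose that $Y(\Sigma)$ is at least the right side. By H\"older's inequality, the operator
\[
P=-\frac{4(n-1)}{n-2}\Delta_h+R_h-(n-1)|df|_h^2
\]
is nonnegative. Let $w>0$ be a first eigenfunction on each component of $\Sigma$. For $h'=w^{4/(n-2)}h$ we have
\[
R_{h'}-(n-1)|df|_{h'}^2=w^{-\frac{n+2}{n-2}}Pw\ge0 .
\]
So we are in the exceptional case of theorem \ref{thm-ext}. There both sides equal $n(n-1)\operatorname{vol}(\Sp^n)^{2/n}$.
\end{proof}

We deduce theorem \ref{thm-pi} from the following statement about paths.

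\begin{thm}\label{thm-path}
Suppose that $R_h\ge n(n-1)$. Consider a path in $\bar M$ that enters from $\Sigma$ along a reversed normal ray, continues for a length $\ell\ge0$ in $M$, and returns to $\Sigma$ along a normal ray. It is homotopic with fixed endpoints to a path in $\Sigma$ of $h$-length at most $\kappa(\ell+\pi)$.
\end{thm}

In particular, any two feet of one point are within distance $\pi\kappa$ of each other. The center of hyperbolic space has antipodal feet, so $\pi\kappa$ cannot be replaced by a number smaller than $\pi$.

\begin{proof}
Let $M'$ be the universal covering. Its boundary $\Sigma'$ is connected, as Witten and Yau showed. Indeed, otherwise there is a locally constant function $v$ on $\Sigma'$ taking both values $\pm1$. Then the real function $\cP v$ has a zero, contrary to lemma \ref{lem-phase}.

Lift the path, and let $y,y'\in\Sigma'$ be the endpoints of the lift. Let $\varphi$ be a smooth function of compact support on $\Sigma'$ with $|d\varphi|_h\le1$. Apply lemma \ref{lem-phase} to $v=e^{i\varphi/\kappa}$. Since $M'$ is simply connected, $\cP v$ has a global argument $\theta$, which is continuous up to $\Sigma'$. Since $\Sigma'$ is connected, $\theta-\varphi/\kappa$ is constant there. Following $\theta$ along the three pieces of the path gives
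\[
\kappa^{-1}|\varphi(y)-\varphi(y')|\le\frac\pi2+\ell+\frac\pi2 .
\]
The supremum of $|\varphi(y)-\varphi(y')|$ over such $\varphi$ is the distance from $y$ to $y'$ in $\Sigma'$. A minimizing geodesic between them projects to the required path.
\end{proof}

\noindent\textbf{Proof of theorem \ref{thm-pi}.}
For (a), attach a normal ray at a point of the loop and apply theorem \ref{thm-path}.

For (b) and (c), fix a small $\epsilon>0$ and triangulate $M_{t_0}$ so finely that all edges have $g$-length at most $\epsilon$. We also require that, under the projection $\Sigma_{t_0}\to\Sigma$, boundary edges have $h$-length and boundary simplices have $h$-diameter at most $\epsilon$. Choose a normal ray from each vertex $p$, with foot $y_p$. Send each boundary edge to its projection, and every other edge to the path given by theorem \ref{thm-path}. This maps the $1$-skeleton into $\Sigma$.

The boundary of each triangle is sent to a loop of length at most $3\kappa(\pi+\epsilon)$ that is contractible in $\bar M$. Let $K$ be the normal subgroup of $\pi_1(\Sigma)$ generated by these loops. Our map induces a homomorphism $\pi_1(M)\to\pi_1(\Sigma)/K$, whose composition with $\pi_1(\Sigma)\to\pi_1(M)$ is the quotient map. Hence the kernel in (b) equals $K$. Only finitely many free homotopy classes in $\Sigma$ contain a loop of length at most $3\kappa(\pi+1)$, and each contains a shortest loop. So for $\epsilon$ small enough, the generators have representatives of length at most $3\pi\kappa$. The last assertion of (b) follows because $\pi_1(\Sigma)\to\pi_1(M)$ is onto.

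For (c), embed $\Sigma$ in $L^\infty(\Sigma)$ by $y\mapsto d_y=d_h(y,\cdot)$. The filling radius \cite{Gr} is the infimum of the numbers $\delta$ such that $\Sigma$ bounds in its $\delta$-neighborhood. Put $\delta=\kappa(\pi+\epsilon)/2$. Send the barycenter of each simplex $T$ to the function
\[
\tfrac12\Bigl(\max_pd_{y_p}+\min_pd_{y_p}\Bigr),
\]
where $p$ runs over the vertices of $T$. By theorem \ref{thm-path}, this function is within $\delta$ of each of these $d_{y_p}$. Extend affinely over the barycentric subdivision. A simplex $T_0\subset\dots\subset T_k$ of the subdivision is mapped into the closed $\delta$-ball about $d_{y_p}$, for any vertex $p$ of $T_0$. On the boundary, the resulting map is within $\epsilon$ of the embedding, and so is linearly homotopic to it inside the $\delta$-neighborhood. Letting $\epsilon\to0$ proves (c). \qed

\medskip
We return to the example of the introduction. The black hole metrics fill $\Sp^1(\lambda)\times\Sp^{n-1}$ exactly when $\lambda\le1/\sqrt{n(n-2)}$ \cite{HP,Wit}. A bound of this kind holds for all fillings, whatever their topology or symmetry.

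\begin{thm}
Let $n\ge3$ and $\lambda\ge1/\sqrt{n-2}$. Suppose that the conformal infinity of $M$ is $\Sp^1(\lambda)\times X^{n-1}$, where $X$ is closed and connected with $R_X\ge(n-1)(n-2)$. Then $\pi_1(\Sp^1)\to\pi_1(M)$ is split injective. If $X$ is the unit sphere, then $M$ is the quotient of $\Hy^{n+1}$ by a translation of length $2\pi\lambda$.
\end{thm}

\begin{proof}
The projection $f$ onto the unit circle has $|df|^2=\lambda^{-2}\le n-2$, so \eqref{eq-hyp} holds. By theorem \ref{thm-ext}, $f$ extends over $\bar M$. This gives the splitting.

Let $X=\Sp^{n-1}$. Pull back the $j$-fold covering of the circle by the extension. We obtain a covering $M_j$ of $M$ with conformal infinity $\Sp^1(j\lambda)\times\Sp^{n-1}$. The Yamabe invariants of these products tend to that of $\Sp^n$ as $j\to\infty$ \cite{Ko,Sch}. Li, Qing and Shi \cite{LQS} proved that for each $\epsilon>0$ there is $\delta>0$ with the following property: if a conformally compact Einstein manifold of dimension $n+1\ge4$ has $Y(\Sigma)\ge(1-\delta)Y(\Sp^n)$, then all its sectional curvatures are within $\epsilon$ of $-1$. Each $M_j$ is locally isometric to $M$, so $M$ has constant curvature $-1$.

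The map $\Z=\pi_1(\Sigma)\to\pi_1(M)$ is both injective and onto. Since $M$ is conformally compact, it is the quotient of $\Hy^{n+1}$ by a single loxodromic isometry. By Liouville's theorem, the conformal infinity determines the group up to conjugacy.
\end{proof}

We end with a nonexistence theorem in higher degree. Let $h_s$ be the homogeneous metric on $\Sp^{4k+3}$ obtained from the unit round metric by multiplying lengths along the fibers of the Hopf map $\Sp^{4k+3}\to\HP^k$ by $s$. For $0<s\le1$ it has positive sectional curvature \cite{VZ}. These metrics are thus joined to the round one through metrics of positive scalar curvature, so the index obstruction of Gursky, Han and Stolz \cite{GH,GHS} to a filling on the ball vanishes. Symmetric fillings for $k=1$ are studied numerically in \cite{Zh}.

\begin{thm}
Let $k\ge1$ and $2ks^4+8k^2s^2\le1$; for example, let $s\le1/(3k)$. Every conformally compact Einstein manifold $M$ with conformal infinity $(\Sp^{4k+3},[h_s])$ has $b_{4j}(M)\ge1$ for $1\le j\le k$. In particular, the ball carries no conformally compact Einstein metric with this conformal infinity.
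\end{thm}

\begin{proof}
By the formulas for the canonical variation \cite[9.70]{Be},
\[
R_{h_s}=6s^{-2}+16k(k+2)-12ks^2 .
\]
Double all lengths in the base $\HP^k$. Its curvature is then at most $1$ and its injectivity radius is $\pi$. The Hopf map $f$ has $|df|^2=16k$, and $n-1=4k+2$. Thus \eqref{eq-hyp} is exactly our assumption on $s$, and $f$ extends over $\bar M$.

Attaching a disc along the boundary gives a map
\[
\bar M\cup D^{4k+4}\longrightarrow\HP^k\cup_fD^{4k+4}=\HP^{k+1}.
\]
The source is a closed manifold, and it is orientable because $M$ is simply connected by the theorem of Witten and Yau. The map is a homeomorphism over the open disc, so it has degree $\pm1$. It is therefore injective on rational cohomology, and the bounds on the Betti numbers follow.
\end{proof}

\end{document}
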